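\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amsfonts,amssymb}
\usepackage[margin=2cm,nohead]{geometry}

\newcommand{\R}{\mathbb R}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}
\title{Superlinear convergence of an interior-point Newton's method\\ without strict complementarity}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study interior-point methods for the generalized equation $F(x)+N_C(x)\ni0$, where $F$ is maximal monotone and $C\subset\R^n$ is a convex set with a $\nu$-self-concordant barrier. We present a path-following Newton's method which has the usual $O(\sqrt\nu\log(1/\varepsilon))$ complexity and converges $Q$-superlinearly whenever the data are definable in an o-minimal structure. Strict complementarity, nondegeneracy and uniqueness of the solution are not assumed. In particular, a polynomial interior-point method converges superlinearly on every semidefinite program that is strictly primal and dual feasible. For these programs the $Q$-order is greater than one, and $O(\log\log(1/\varepsilon))$ Newton steps reduce the duality gap by the factor $\varepsilon$, with a constant that depends only on the dimensions. The analysis combines a Kantorovich's theorem for strongly regular generalized equations with a new predictor, which iterates the triangular affine map carrying one Dikin ellipsoid of the central path onto the next. We also show that definability cannot be omitted.

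\medskip
\noindent{\bf Keywords:} Newton's method, majorant function, interior-point method, semidefinite programming, strict complementarity, superlinear convergence.
\end{abstract}

\section{Introduction}\label{sec:int}
The subject of this paper is the monotone generalized equation
\begin{equation}\label{eq:ge}
F(x)+N_C(x)\ni0,
\end{equation}
where $F:\R^n\rightrightarrows\R^n$ is maximal monotone, $C$ is the closure of a nonempty open convex set $\Omega\subset\R^n$ and $N_C$ is its normal cone mapping. When $F\equiv\{c\}$, the inclusion says that $x$ minimizes $\ip{c}{\cdot}$ over $C$. This is a semidefinite program if $C$ is described by a linear matrix inequality. When $F$ is affine and $C$ is a cone, \eqref{eq:ge} is a monotone linear complementarity problem.

Interior-point methods take the gradient $f$ of a $\nu$-self-concordant barrier for $\Omega$ and follow the solution $x(t)$ of
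\begin{equation}\label{eq:path}
f(x)+tF(x)\ni0
\end{equation}
as $t\to\infty$. The curve $x(\cdot)$ is the \emph{central path}, and $x(t)$ solves \eqref{eq:ge} up to a gap $\nu/t$. Points of the path are computed by Newton's method in the form given by N.~H.~Josephy \cite{Josephy}, in which only $f$ is linearized:
\begin{equation}\label{eq:newton}
f(x)+f'(x)(x_+-x)+tF(x_+)\ni0 .
\end{equation}
One such step permits the multiplication of $t$ by a factor of the form $1+\mathrm{const}/\sqrt\nu$; see Yu.~Nesterov and A.~Nemirovskii \cite{NN} and, for set-valued $F$, Q.~Tran-Dinh, T.~Sun and S.~Lu \cite{TSL}. Thus the gap decreases linearly. A method is $Q$-superlinear when its parameters satisfy $t_{k+1}/t_k\to\infty$.

For linear programming, Y.~Ye, O.~G\"uler, R.~A.~Tapia and Y.~Zhang \cite{YGTZ} showed that polynomial complexity is compatible with quadratic convergence. Every solvable linear program has a strictly complementary solution. A monotone linear complementarity problem may have none, and R.~D.~C.~Monteiro and S.~J.~Wright \cite{MW} proved that a large class of methods is then at best linear. Over the nonnegative orthant this obstacle was overcome in \cite{Mizuno,SWM,Sturm}, using the fact that the degenerate variables behave like $t^{-1/2}$. For semidefinite programming, superlinear convergence was obtained by M.~Kojima, M.~Shida and S.~Shindoh \cite{KSS}, F.~A.~Potra and R.~Sheng \cite{PS}, Z.-Q.~Luo, J.~F.~Sturm and S.~Zhang \cite{LSZ}, and F.~Alizadeh, J.-P.~A.~Haeberly and M.~L.~Overton \cite{AHO}. All these results assume strict complementarity. The theorems of Yu.~Nesterov and L.~Tun\c{c}el \cite{NT} for hyperbolicity cones require a sharp solution. Smoothing Newton methods can dispense with strict complementarity under primal and dual nondegeneracy, see \cite{ChanSun}, but come with no polynomial bound. As far as we know, it has remained open since the 1990s whether a polynomial interior-point method can converge superlinearly on all strictly feasible semidefinite programs.

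The difficulty is that the path can approach its limit with many different exponents, which are unknown and may be exponentially small; see Remark~\ref{re:chain}. J.~X.~da~Cruz~Neto, O.~P.~Ferreira and R.~D.~C.~Monteiro \cite{CFM} found a class of degenerate programs whose path is analytic in $t^{-1/4}$. S.~Basu and A.~Mohammad-Nezhad \cite{BM} studied the exponent of such a reparametrization in general, and computed it by a symbolic algorithm of exponential complexity. Fractional power series are also the basis of the endgames for singular polynomial systems \cite{MSW}; a superlinear endgame for corank one has been given recently in \cite{KKZ}. For problems involving exponentials or entropies, such series need not exist.

In this paper we answer the question affirmatively, for all problems \eqref{eq:ge} with data definable in an o-minimal structure. We cast our estimates for the Newton step in the framework of O.~P.~Ferreira and G.~N.~Silva \cite{FS}. They control the iteration \eqref{eq:newton} by strong regularity, in the sense of S.~M.~Robinson \cite{Robinson}, of the partial linearization \emph{at the starting point}, by a perturbation lemma and by a scalar majorant function. Nothing is assumed at the solution, and the same is true here. Although \eqref{eq:ge} may be very degenerate, every partial linearization of \eqref{eq:path} is strongly regular with constant one in the local norm of the barrier, and the Smale-type majorant of \cite{FS} serves for all $t$. Hence Newton's method converges on a Dikin ellipsoid of fixed radius around each $x(t)$, and consecutive ellipsoids are comparable. The estimates that express this, in Section~\ref{sec:pre}, are essentially known \cite{NN,TSL}; for the relation between Kantorovich-type theorems and interior-point theory see also \cite{ABM,Potra,RS}.

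What is new is that we extrapolate the ellipsoids together with their centers. Exactly one affine map, whose linear part is upper triangular with positive diagonal, carries one ellipsoid onto the next. In the coordinates of the first ellipsoid this map is a bounded definable function of $t$, so it has a limit. Its powers therefore predict the path over longer and longer stretches. No exponent is estimated, and only the gradient and the Hessian of the barrier are used. The predictor may be seen as a matrix analogue of Aitken's $\Delta^2$ process. We borrow shrinking neighborhoods of the path from \cite{KSS,LSZ}, and we note that o-minimality was used in \cite{GP} to prove that central paths converge.

The remaining sections are arranged in this way. Section~\ref{sec:pre} collects notation, the Kantorovich estimates and some facts about definable functions. Section~\ref{sec:main} describes the method and states the main theorem. The predictor is analyzed in Section~\ref{sec:basic} and the theorem is proved in Section~\ref{sec:conv}. Section~\ref{sec:special} treats semidefinite and other conic problems, and gives a lower bound for arbitrary barriers. We close with comments in Section~\ref{sec:final}.

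\section{Preliminaries}\label{sec:pre}
The Euclidean norm of a vector and the spectral norm of a matrix are written $\|\cdot\|$, and the Frobenius norm is $\|\cdot\|_F$.

\begin{definition}
Let $\nu\ge1$. A $C^3$ function $\varphi:\Omega\to\R$ with positive definite Hessian is a $\nu$-self-concordant barrier if it tends to $+\infty$ at every boundary point of $\Omega$ and
$$
|\varphi'''(x)[h,h,h]|\le2\,\varphi''(x)[h,h]^{3/2},\qquad \varphi'(x)[h]^2\le\nu\,\varphi''(x)[h,h],\qquad\forall~x\in\Omega,\ h\in\R^n.
$$
\end{definition}

We put $f:=\nabla\varphi$, $\|h\|_x:=\ip{f'(x)h}{h}^{1/2}$ and $\|v\|_x^*:=\ip{f'(x)^{-1}v}{v}^{1/2}$. The balls of $\|\cdot\|_x$ centered at $x$ are the \emph{Dikin ellipsoids}. The next statement is standard; see \cite[Chapter 2]{NN}. Its first part takes the place of the Banach Perturbation Lemma of \cite{FS}.

\begin{proposition}\label{pr:sc}
Let $x\in\Omega$. If $r:=\|y-x\|_x<1$, then $y\in\Omega$ and
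\begin{equation}\label{eq:banach}
(1-r)^2f'(x)\preceq f'(y)\preceq(1-r)^{-2}f'(x).
\end{equation}
Moreover, $\|f(x)\|_x^*\le\sqrt\nu$ and $\ip{f(x)}{z-x}\le\nu$ for all $z\in C$.
\end{proposition}

For $x\in\Omega$ and $t>0$, the \emph{partial linearization} of $f+tF$ at $x$ is
$$
L_{t,x}(y):=f(x)+f'(x)(y-x)+tF(y),\qquad y\in\R^n .
$$
It is strongly regular in the following global sense.

\begin{lemma}\label{le:sr}
The inverse $L_{t,x}^{-1}$ is single-valued and defined on all of $\R^n$, and
$$
\|L_{t,x}^{-1}(u)-L_{t,x}^{-1}(v)\|_x\le\|u-v\|_x^*,\qquad\forall~u,v\in\R^n .
$$
\end{lemma}
\begin{proof}
The mapping $tf'(x)^{-1}F$ is maximal monotone for the inner product $\ip{f'(x)\,\cdot}{\cdot}$. So $L_{t,x}$ is onto by Minty's theorem \cite[Theorem 12.12]{RW}. If $u\in L_{t,x}(y)$ and $v\in L_{t,x}(z)$, the monotonicity of $F$ gives $\|y-z\|_x^2\le\ip{u-v}{y-z}\le\|u-v\|_x^*\|y-z\|_x$.
\end{proof}

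We can now define the Newton mapping, the length of the Newton step and the linearization error:
$$
\mathcal N_t(x):=L_{t,x}^{-1}(0),\qquad b_t(x):=\|\mathcal N_t(x)-x\|_x,\qquad E(x,y):=f(y)-f(x)-f'(x)(y-x).
$$
A \emph{Newton step} is one evaluation of $\mathcal N_t$, and $\mathcal N_t^i$ denotes the $i$-fold iterate. Since $L_{t,x}(x)=f(x)+tF(x)$, Lemma~\ref{le:sr} shows that
\begin{equation}\label{eq:res}
u\in f(x)+tF(x)\quad\Longrightarrow\quad b_t(x)\le\|u\|_x^* .
\end{equation}
Also, $y\in\Omega$ solves \eqref{eq:path} if and only if $y=L_{t,x}^{-1}(-E(x,y))$. There is at most one solution, because $f$ is strictly monotone. We call it $x(t)$ when it exists.

Our majorant function is $\psi(r):=r/(1-r)-2r+b$, for $r\in[0,1)$ and a constant $b\ge0$. By \eqref{eq:banach}, the norm of $f'(y)-f'(x)$ as an operator from $\|\cdot\|_x$ to $\|\cdot\|_x^*$ is at most $\psi'(r)-\psi'(0)$, where $r=\|y-x\|_x<1$. Integration along the segment from $x$ to $y$ yields
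\begin{equation}\label{eq:err}
\|E(x,y)\|_x^*\le\psi(r)-\psi(0)-\psi'(0)r=\frac{r^2}{1-r}.
\end{equation}
The following is the version of Kantorovich's theorem that we use.

\begin{proposition}\label{pr:kant}
Let $x\in\Omega$ and $t>0$ satisfy $b:=b_t(x)\le1/8$, and let $y:=\mathcal N_t(x)$. Then:
\begin{itemize}
\item[{\rm(a)}] $x(t)$ exists, $\|x(t)-x\|_x\le2b$ and $\|x-x(t)\|_{x(t)}\le3b$;
\item[{\rm(b)}] $y\in\Omega$ and $b_{t'}(y)\le|1-t'/t|\sqrt\nu+2(t'/t)b^2$ for all $t'>0$; in particular $b_t(y)\le2b^2$;
\item[{\rm(c)}] there is $v\in F(y)$ such that $\ip{v}{y-z}\le2\nu/t$ for all $z\in C$.
\end{itemize}
\end{proposition}
\begin{proof}
We have $\psi(2b)=4b^2/(1-2b)-b\le0$. If $\|z-x\|_x\le2b$, then Lemma~\ref{le:sr} and \eqref{eq:err} give
$$
\|L_{t,x}^{-1}(-E(x,z))-x\|_x\le b+\frac{4b^2}{1-2b}=2b+\psi(2b)\le2b .
$$
By Brouwer's theorem, the continuous mapping $z\mapsto L_{t,x}^{-1}(-E(x,z))$ has a fixed point in this ellipsoid, and the fixed point is $x(t)$. By \eqref{eq:banach}, $\|x-x(t)\|_{x(t)}\le2b/(1-2b)\le3b$. This proves (a).

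Since $b<1$, we have $y\in\Omega$. Let $e:=E(x,y)$ and $g:=f(y)-e$. The definition of $y$ says that $-g\in tF(y)$. From \eqref{eq:banach} and \eqref{eq:err} we get $\|e\|_y^*\le b^2/(1-b)^2\le2b^2$. Now
$$
(1-t'/t)f(y)+(t'/t)e=f(y)-(t'/t)g\in f(y)+t'F(y),
$$
so (b) follows from \eqref{eq:res} and Proposition~\ref{pr:sc}.

To prove (c), apply (a) at the point $y$, with $F$ replaced by the constant mapping $-g/t$. The Newton step then has length $\|e\|_y^*\le1/32$. So there is $y'\in\Omega$ with $f(y')=g$ and $\|y-y'\|_{y'}\le1$. For $v:=-g/t$ and $z\in C$, Proposition~\ref{pr:sc} gives
$$
t\ip{v}{y-z}=\ip{f(y')}{z-y'}+\ip{f(y')}{y'-y}\le\nu+\sqrt\nu\le2\nu. \qedhere
$$
\end{proof}

Conversely, the Newton step is short near the path.

\begin{lemma}\label{le:conv}
If $x(t)$ exists and $\|z-x(t)\|_{x(t)}\le e\le1/4$, then $z\in\Omega$ and $b_t(z)\le2e$.
\end{lemma}
\begin{proof}
By Proposition~\ref{pr:sc}, $z\in\Omega$ and $r:=\|x(t)-z\|_z\le e/(1-e)$. Since $x(t)=L_{t,z}^{-1}(-E(z,x(t)))$, Lemma~\ref{le:sr} and \eqref{eq:err} imply $b_t(z)\le r+r^2/(1-r)=r/(1-r)\le e/(1-2e)\le2e$.
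\end{proof}

Throughout, \emph{definable} means definable, with real parameters, in a fixed o-minimal expansion of the real field. A mapping is definable when its graph is. We use two properties, for which see \cite{vdD}. Anything described by a first-order formula in terms of definable objects is definable; this includes derivatives. By the monotonicity theorem, \emph{a bounded definable function $[\tau,\infty)\to\R$ has a limit at infinity}. The semialgebraic sets form an o-minimal structure. By a theorem of A.~J.~Wilkie \cite{Wilkie}, so do the sets definable from polynomials and the exponential function; that structure is denoted by $\R_{\exp}$.

In the semialgebraic case we need a quantitative form of the existence of limits. A \emph{semialgebraic family} of sets is a collection of fibers $Z_a=\{z:(a,z)\in Z\}$ of a single semialgebraic set $Z$.

\begin{proposition}\label{pr:deg}
For every semialgebraic family of subsets of $\R^2$ there is an integer $D\ge1$ such that each member with empty interior lies in the zero set of a nonzero polynomial of degree at most $D$.
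\end{proposition}
\begin{proof}
Membership in $Z$ is decided by the signs of finitely many polynomials $g_i(a,z)$. Fix $a$, and let $P$ be the product of those $g_i(a,\cdot)$ that are not identically zero. Near a point where $P\ne0$ all the signs are constant. So if such a point belongs to $Z_a$, it is interior to $Z_a$.
\end{proof}

The next lemma is a Newton polygon argument. It says that a bounded algebraic function is almost constant away from a few scales.

\begin{lemma}\label{le:osc}
Let $q>1$, $\tau>0$ and $D\ge1$. Let $u:[\tau,\infty)\to[-2,2]$ be continuous, with $P(t,u(t))\equiv0$ for a nonzero polynomial $P$ of degree at most $D$. Then there is a set $\Sigma\subset\R$ of at most $D^2$ points with the following property. If $\rho>0$ and an interval $J\subset[\log_q\tau,\infty)$ is at distance at least $\rho$ from $\Sigma$, then
$$
|u(q^s)-u(q^{s'})|\le48D\,q^{-\rho/D},\qquad\forall~s,s'\in J .
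$$
\end{lemma}
\begin{proof}
Write $P(t,u)=\sum_{i=0}^Dt^iP_i(u)$ and let $w_i$ be the largest absolute value of a coefficient of $P_i$. For $i\ne l$ with $w_iw_l\ne0$, let $\sigma_{il}$ be the solution $s$ of $w_iq^{is}=w_lq^{ls}$. Let $\Sigma$ be the set of these numbers; there are at most $D(D+1)/2\le D^2$ of them. We have $w_lq^{ls}/(w_iq^{is})=q^{(l-i)(s-\sigma_{il})}$, and on $J$ the exponent has constant sign and absolute value at least $\rho$. Hence there is one index $i$ with $w_i>0$ such that $w_lq^{ls}\le q^{-\rho}w_iq^{is}$ for all $l\ne i$ and $s\in J$. Since $|P_l|\le(D+1)2^Dw_l$ on $[-2,2]$, the equation $P=0$ gives
$$
|P_i(u(q^s))|\le D(D+1)2^Dq^{-\rho}w_i,\qquad\forall~s\in J .
$$
Suppose that $\lambda:=|u(q^s)-u(q^{s'})|>0$. By the intermediate value theorem, this bound on $|P_i|$ holds on a subinterval of $[-2,2]$ of length $\lambda$. Interpolate $P_i$ at $D+1$ points of that interval with spacing $\lambda/D$. The coefficients of each Lagrange basis polynomial are at most $(3D/\lambda)^D$ in absolute value. Therefore
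$$
w_i\le D(D+1)^22^Dq^{-\rho}w_i\,(3D/\lambda)^D,
$$
and the result follows from $D(D+1)^2\le8^D$.
\end{proof}

\section{A superlinear path-following Newton's method}\label{sec:main}
This section presents the method and its convergence theorem. First we fix the constants
\begin{equation}\label{eq:const}
q:=1+\frac1{32\sqrt\nu},\qquad p:=\lceil\log_2(10+\log_2n)\rceil,\qquad\beta:=\frac1{16\sqrt n},\qquad\beta_j:=4^{-j}\beta,\qquad\delta_j:=8\beta_j^4 .
\end{equation}
Note that $\ln q\ge(q-1)/q\ge1/(33\sqrt\nu)$. For $x\in\Omega$, let $R(x)$ be the Cholesky factor of $f'(x)$, that is, the upper triangular matrix with positive diagonal such that $f'(x)=R(x)^TR(x)$.

When prediction fails, the method takes a few classical short steps. The \emph{safeguard}, applied to a pair $(w,t)$, computes $w_0:=w$ and $w_{i+1}:=\mathcal N_{q^it}(w_i)$ for $i=0,\dots,p$, and returns
$$
t_+:=q^pt,\qquad x_+:=\mathcal N_{t_+}^p(w_p),\qquad y_+:=\mathcal N_{qt_+}^p(w_{p+1}),\qquad j_+:=1 .
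$$
It uses $3p+1\le4p$ Newton steps. The method keeps approximations $x_k$ and $y_k$ of $x(t_k)$ and $x(qt_k)$, and a power of two $j_k$.

\medskip
\noindent{\bf Algorithm.} Given $w\in\Omega$ and $\tau>0$, obtain $(t_0,x_0,y_0,j_0)$ by applying the safeguard to $(w,\tau)$. For $k=0,1,\ldots$:
\begin{itemize}
\item[1.] Define the affine map and the predicted points
\begin{equation}\label{eq:pred}
\Phi_k(z):=y_k+R(y_k)^{-1}R(x_k)(z-x_k),\qquad z_i:=\Phi_k^i(x_k).
\end{equation}
\item[2.] Try $j=2j_k,\ j_k,\ \ldots,\ 1$, halving each time, and stop at the first acceptable value. A value $j$ is \emph{acceptable} if
\begin{equation}\label{eq:test}
z_i\in\Omega\quad\mbox{and}\quad b_{q^it_k}(z_i)\le\beta_j,\qquad i=j,\ j+1 .
\end{equation}
\item[3.] If an acceptable $j$ was found, set
$$
t_{k+1}:=q^jt_k,\qquad x_{k+1}:=\mathcal N_{t_{k+1}}^2(z_j),\qquad y_{k+1}:=\mathcal N_{qt_{k+1}}^2(z_{j+1}),\qquad j_{k+1}:=j .
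$$
Otherwise obtain $(t_{k+1},x_{k+1},y_{k+1},j_{k+1})$ by applying the safeguard to $(x_k,t_k)$.
\end{itemize}

Here is our main result.

\begin{theorem}\label{th:main}
Let $f$ be the gradient of a $\nu$-self-concordant barrier for $\Omega\subset\R^n$ and let $F:\R^n\rightrightarrows\R^n$ be maximal monotone. Suppose that $w\in\Omega$ and $\tau>0$ satisfy $b_\tau(w)\le1/8$. Then $x(t)$ exists for all $t\ge\tau$, the algorithm is well defined, $x_k\in\Omega$, and there are $v_k\in F(x_k)$ such that
\begin{equation}\label{eq:gap}
\sup_{z\in C}\ \ip{v_k}{x_k-z}\le\frac{2\nu}{t_k},\qquad k=0,1,\ldots .
\end{equation}
For every $T\ge\tau$, the number $\mathcal C(T)$ of Newton steps used to produce an iterate with $t_k\ge T$ satisfies
\begin{equation}\label{eq:poly}
\mathcal C(T)\le330\sqrt\nu\,\ln(T/\tau)+4p .
\end{equation}
Suppose that
\begin{itemize}
\item[{\bf h1)}] $f$ and $F$ are definable in the same o-minimal structure.
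\end{itemize}
Then the first $k$ iterations use at most $6k+O(1)$ Newton steps, and $\{1/t_k\}$ converges $Q$-superlinearly:
\begin{equation}\label{eq:super}
\lim_{k\to\infty}\frac{t_k}{t_{k+1}}=0 .
\end{equation}
Suppose, more strongly, that
\begin{itemize}
\item[{\bf h2)}] $f$ and $F$ are semialgebraic.
\end{itemize}
Then there are $\theta>0$ and $\kappa>0$ such that
\begin{equation}\label{eq:order}
\limsup_{k\to\infty}\frac{t_k^{1+\theta}}{t_{k+1}}<\infty,\qquad\qquad\mathcal C(T)\le\kappa\ln\big(2+\ln(T/\tau)\big),\quad\forall~T\ge\tau .
\end{equation}
If $n$ and $\nu$ are fixed and the graphs of $f$ and $F$ range over semialgebraic families, the same $\theta$ and $\kappa$ serve for all these problems and all admissible $(w,\tau)$.

Finally, let $\{x(t):t\ge\tau\}$ be bounded. Under {\bf h1}, $\{x_k\}$ converges to a solution $x_*$ of \eqref{eq:ge}. Under {\bf h2}, $\|x_k-x_*\|=O(t_k^{-\alpha})$ for some $\alpha>0$.
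\end{theorem}

\begin{remark}
The counts include the Newton steps spent on rejected trials. Apart from Newton steps and membership tests, iteration $k$ needs two Cholesky factorizations and, by repeated squaring, $O(1+\log j_k)$ products of matrices of order $n+1$. As long as $t_k<T$ we have $j_k\le33\sqrt\nu\ln(T/\tau)$. The only parameters of the algorithm are $n$ and $\nu$; it does not need to know whether {\bf h1} or {\bf h2} holds.
\end{remark}

For the rest of this section $f$, $F$, $w$ and $\tau$ are as in the first two sentences of Theorem~\ref{th:main}. Conditions {\bf h1} and {\bf h2} are mentioned where they are used.

\subsection{Basic results}\label{sec:basic}
Here we relate the accuracy of the predictor \eqref{eq:pred} to the variation of one bounded matrix function along the path. We start with the path itself.

\begin{proposition}\label{pr:path}
The point $x(t)$ exists for all $t\ge\tau$, depends continuously on $t$, and $\|x(qt)-x(t)\|_{x(t)}\le1/16$.
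\end{proposition}
\begin{proof}
Proposition~\ref{pr:kant}(a) gives $x(\tau)$. Suppose that $x=x(t)$ exists and $|1-t'/t|\le q-1$. Then $(1-t'/t)f(x)\in f(x)+t'F(x)$, so $b_{t'}(x)\le|1-t'/t|\sqrt\nu\le1/32$ by \eqref{eq:res}. Hence $x(t')$ exists and $\|x(t')-x\|_x\le2|1-t'/t|\sqrt\nu$. All three claims follow.
\end{proof}

We identify an affine map of $\R^n$ with a matrix of order $n+1$ in the usual way. For $x,y\in\Omega$ define
$$
G(x):=\begin{pmatrix}R(x)^{-1}&x\\0&1\end{pmatrix},\qquad
\Gamma(x,y):=G(x)^{-1}G(y)=\begin{pmatrix}R(x)R(y)^{-1}&R(x)(y-x)\\0&1\end{pmatrix}.
$$
The map $G(x)$ carries the Euclidean unit ball onto the unit Dikin ellipsoid at $x$. Clearly
$$
\Gamma(x,y)\Gamma(y,z)=\Gamma(x,z),\qquad\Gamma(x,y)^{-1}=\Gamma(y,x),\qquad\Phi_k=G(y_k)G(x_k)^{-1}.
$$

\begin{lemma}\label{le:frame}
If $r:=\|y-x\|_x\le1/8$, then
$$
\|\Gamma(x,y)\|\le\frac43,\qquad\|\Gamma(x,y)^{-1}\|\le\frac43,\qquad\|\Gamma(x,y)-I\|\le4\sqrt n\,r .
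$$
\end{lemma}
\begin{proof}
Let $U:=R(x)R(y)^{-1}$. By \eqref{eq:banach}, its singular values $\sigma_i$ lie in $[1-r,(1-r)^{-1}]$. Also $\|R(x)(y-x)\|=r\le1/8$ and $\|R(y)(x-y)\|\le r/(1-r)\le1/7$. So the first two norms are at most $8/7+1/7<4/3$.

The matrix $U$ is triangular with positive diagonal. Hence the inequality $a\ge1+\ln a$ gives $\tr U\ge n+\ln\det U=n+\sum_i\ln\sigma_i$. Using the same inequality with $a=\sigma_i^{-2}$, we obtain
$$
\|U-I\|_F^2=\sum_i\sigma_i^2-2\tr U+n\le\sum_i(\sigma_i^2-1-2\ln\sigma_i)\le\sum_i(\sigma_i-\sigma_i^{-1})^2\le9nr^2 .
$$
Thus $\|\Gamma(x,y)-I\|\le3\sqrt n\,r+r\le4\sqrt n\,r$.
\end{proof}

For $t\ge\tau$ and an integer $j\ge1$, define the \emph{transition matrix} of the path and its oscillation by
$$
M(t):=\Gamma\big(x(t),x(qt)\big),\qquad\qquad\omega(t,j):=\max_{0\le i\le j}\|M(q^it)-M(t)\| .
$$
By Proposition~\ref{pr:path} and Lemma~\ref{le:frame}, $M$ is continuous and
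\begin{equation}\label{eq:M}
\|M(t)\|\le\frac43,\qquad\|M(t)^{-1}\|\le\frac43,\qquad\forall~t\ge\tau .
\end{equation}
As in \cite{FS}, the induction is carried by a family of sets which the iteration maps into one another:
$$
K(t,j):=\big\{(x,y)\in\Omega\times\Omega~:~b_t(x)\le\delta_j,\quad b_{qt}(y)\le\delta_j\big\}.
$$

\begin{proposition}\label{pr:inv}
The algorithm is well defined and $(x_k,y_k)\in K(t_k,j_k)$ for all $k$. Moreover, $x_k=\mathcal N_{t_k}(\hat x_k)$ for a computed point $\hat x_k\in\Omega$ with $b_{t_k}(\hat x_k)\le1/8$.
\end{proposition}
\begin{proof}
We use Proposition~\ref{pr:kant}(b) repeatedly. Apply the safeguard to a pair $(w_0,t)$ with $b_t(w_0)\le1/8$. If $b_{q^it}(w_i)\le1/8$, then $w_{i+1}\in\Omega$ and $b_{q^{i+1}t}(w_{i+1})\le1/32+q/32\le1/8$. So the bound $1/8$ holds for $i=0,\dots,p+1$. A Newton step with a fixed parameter replaces $2b$ by at most $(2b)^2$. After $p$ such steps, $2b\le4^{-2^p}\le2^{-20}n^{-2}=2\delta_1$. Hence $(x_+,y_+)\in K(t_+,1)$.

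If a value $j$ is accepted, two Newton steps are applied to points with $b\le\beta_j\le1/8$, and the results have $b\le2(2\beta_j^2)^2=\delta_j$. Since $b_\tau(w)\le1/8$ and $\delta_j\le1/8$, the claims follow by induction on $k$.
\end{proof}

The next lemma is the main estimate of the paper.

\begin{lemma}\label{le:pred}
Let $t\ge\tau$, and let $x,y\in\Omega$ satisfy $b_t(x)\le\delta$ and $b_{qt}(y)\le\delta$, where $\sqrt n\,\delta\le1/64$. Put $\Phi:=G(y)G(x)^{-1}$. Then, for every $j\ge1$,
$$
\|\Phi^i(x)-x(q^it)\|_{x(q^it)}\le4^i\big(31\sqrt n\,\delta+\omega(t,j)\big),\qquad i=0,1,\dots,j+1 .
$$
\end{lemma}
\begin{proof}
Write $\bar x_i:=x(q^it)$, $M_i:=M(q^it)$, $\widetilde M:=\Gamma(x,y)$ and $\eta:=31\sqrt n\,\delta+\omega(t,j)$. Proposition~\ref{pr:kant}(a) and Lemma~\ref{le:frame} give
$$
\|\Gamma(x,\bar x_0)-I\|\le8\sqrt n\,\delta,\qquad\|\Gamma(\bar x_0,x)-I\|\le12\sqrt n\,\delta,\qquad\|\Gamma(\bar x_1,y)-I\|\le12\sqrt n\,\delta,
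$$
and $\|\Gamma(\bar x_1,y)\|\le4/3$. Since $\widetilde M=\Gamma(x,\bar x_0)M_0\Gamma(\bar x_1,y)$, we have
$$
\widetilde M-M_0=\big(\Gamma(x,\bar x_0)-I\big)M_0\Gamma(\bar x_1,y)+M_0\big(\Gamma(\bar x_1,y)-I\big).
$$
By \eqref{eq:M}, the norm of this matrix is at most $(128/9+16)\sqrt n\,\delta\le31\sqrt n\,\delta$. Consequently
\begin{equation}\label{eq:Mt}
\|\widetilde M\|\le2,\qquad\qquad\|\widetilde M-M_i\|\le\eta,\quad i=0,\dots,j .
\end{equation}
We compare the predicted ellipsoid with the true one through the matrix
$$
W_i:=G(\bar x_i)^{-1}\Phi^iG(x)=G(\bar x_i)^{-1}G(x)\widetilde M^{\,i}.
$$
Then $W_0=\Gamma(\bar x_0,x)$ and $W_{i+1}=M_i^{-1}W_i\widetilde M$, so that
$$
W_{i+1}-I=M_i^{-1}\big[(W_i-I)\widetilde M+\widetilde M-M_i\big].
$$
By \eqref{eq:M} and \eqref{eq:Mt}, the numbers $e_i:=\|W_i-I\|$ satisfy $e_0\le\eta$ and $e_{i+1}\le\frac83e_i+\frac43\eta$ for $i\le j$. By induction, $e_i\le4^i\eta$ for $i\le j+1$. Finally, the first $n$ entries of the last column of $W_i-I$ form the vector $R(\bar x_i)(\Phi^i(x)-\bar x_i)$, whose norm is $\|\Phi^i(x)-\bar x_i\|_{\bar x_i}$.
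\end{proof}

\begin{proposition}\label{pr:accept}
In iteration $k$, every integer $j$ with $1\le j\le2j_k$ and $\omega(t_k,j)\le16^{-j-1}\beta$ is acceptable.
\end{proposition}
\begin{proof}
By Proposition~\ref{pr:inv}, Lemma~\ref{le:pred} applies to $(x_k,y_k)$ with $\delta:=\delta_{j_k}$. Since $j\le2j_k$, we have $\delta=8\beta^4256^{-j_k}\le8\beta^416^{-j}$. Using $\sqrt n\,\beta^3\le1/4096$, we get for $i=j,j+1$
$$
\|z_i-x(q^it_k)\|_{x(q^it_k)}\le4^{j+1}16^{-j}\beta\Big(248\sqrt n\,\beta^3+\frac1{16}\Big)\le\frac{\beta_j}2 .
$$
Lemma~\ref{le:conv} now gives \eqref{eq:test}.
\end{proof}

\subsection{Convergence analysis}\label{sec:conv}
Theorem~\ref{th:main} follows from Propositions~\ref{pr:path} and \ref{pr:inv} and the four corollaries below. Let $s_k:=\log_qt_k$. The difference $s_{k+1}-s_k$ equals $j_{k+1}$ after an accepted trial. After the safeguard it equals $p$, and $j_{k+1}=1$. In both cases
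\begin{equation}\label{eq:incr}
1\le j_{k+1}\le s_{k+1}-s_k\le p\,j_{k+1}.
\end{equation}

\begin{corollary}\label{co:poly}
The initialization and the first $k$ iterations use at most $6k+4p\,a_k$ Newton steps, where $a_k$ is the number of calls to the safeguard among them. Moreover, \eqref{eq:gap} and \eqref{eq:poly} hold.
\end{corollary}
\begin{proof}
Iteration $i$ tries exactly $2+\log_2j_i-\log_2j_{i+1}$ values of $j$, whether or not one is accepted. Since $j_0=1$, the first $k$ iterations try at most $2k$ values. A trial costs at most two Newton steps, and an accepted trial costs two more. This proves the first claim.

Let $\ell:=\log_q(T/\tau)\le33\sqrt\nu\ln(T/\tau)$ and let $k$ be the first index with $t_k\ge T$. The initialization increases $\log_qt$ by $p\ge1$, as does every other call to the safeguard, and each iteration increases it by at least one. All these stages but the last end with $t<T$. Hence $k\le\ell$ and $a_k\le\ell/p+1$. So $\mathcal C(T)\le10\ell+4p$, which gives \eqref{eq:poly}. Inequality \eqref{eq:gap} follows from Propositions~\ref{pr:inv} and \ref{pr:kant}(c).
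\end{proof}

\begin{corollary}\label{co:super}
Under {\bf h1}, $j_k\to\infty$. Consequently the safeguard is called only finitely often, the first $k$ iterations use at most $6k+O(1)$ Newton steps, and \eqref{eq:super} holds.
\end{corollary}
\begin{proof}
The graph of the path is $\{(t,x):t\ge\tau,\ x\in\Omega,\ -f(x)/t\in F(x)\}$, which is definable. The mapping $f'$ is definable and the Cholesky factorization is semialgebraic. Hence $M$ is definable. It is bounded by \eqref{eq:M}, so it has a limit as $t\to\infty$.

Fix a power of two $J\ge2$. We have $t_k\to\infty$ by \eqref{eq:incr}, so $\omega(t_k,J)\le16^{-J-1}\beta$ for all large $k$. For such $k$, Proposition~\ref{pr:accept} shows that $\min\{2j_k,J\}$ is acceptable. Thus $j_{k+1}\ge\min\{2j_k,J\}$, and therefore $j_k\ge J$ for all large $k$. Since $J$ is arbitrary, $j_k\to\infty$. The other claims follow from \eqref{eq:incr}, Corollary~\ref{co:poly} and the fact that the safeguard returns $j_+=1$.
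\end{proof}

\begin{corollary}\label{co:order}
Under {\bf h2}, \eqref{eq:order} holds, with constants that are uniform in the sense stated in Theorem~\ref{th:main}.
\end{corollary}
\begin{proof}
The graph of each entry of $M$ is described by a first-order formula in terms of $\tau$ and the graphs of $f$ and $F$. By the Tarski--Seidenberg theorem, it ranges over a semialgebraic family when the data do. A single problem is a special case. Proposition~\ref{pr:deg} gives one integer $D$ such that Lemma~\ref{le:osc} applies to every entry of $M$, for every problem in the family and every admissible $\tau$. Let $\Sigma$ consist of $s_0$ and the points supplied by that lemma for all the entries, so that $|\Sigma|\le(n+1)^2D^2+1$. Put
$$
A:=132\sqrt\nu\,D\ln(2^{19}Dn^2),\qquad\qquad d_k:=\dist(s_k,\Sigma),
$$
and note that $A\ge p\ge4$. We claim that
\begin{equation}\label{eq:jd}
j_{k+1}\ge d_k/A,\qquad k=0,1,\ldots .
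\end{equation}

Let $1\le j\le2d_k/A$. The interval $[s_k,s_k+j]$ is at distance at least $Aj/2-j\ge Aj/4$ from $\Sigma$. The norm of a matrix of order $n+1$ is at most $2n$ times its largest entry in absolute value. So Lemma~\ref{le:osc} and $\ln q\ge1/(33\sqrt\nu)$ give
$$
\omega(t_k,j)\le96Dn\,q^{-Aj/(4D)}\le96Dn\,(2^{19}Dn^2)^{-j}\le\frac{96}{2^{15}n}\,16^{-j}\le16^{-j-1}\beta .
$$
By Proposition~\ref{pr:accept}, every power of two $j\ge1$ not exceeding $\min\{2j_k,2d_k/A\}$ is acceptable. Together with $j_{k+1}\ge1$, this shows that
$$
j_{k+1}\ge\min\{2j_k,\ d_k/A\}.
$$
Now \eqref{eq:jd} holds for $k=0$, because $d_0=0$. If it holds for $k-1$, then \eqref{eq:incr} gives $d_k\le d_{k-1}+pj_k\le2Aj_k$, so the minimum above equals $d_k/A$. This proves the claim. With \eqref{eq:incr}, we conclude that
\begin{equation}\label{eq:step}
s_{k+1}-s_k\ge\max\{1,\ d_k/A\},\qquad k=0,1,\ldots .
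\end{equation}

Let $\sigma_*:=\max\Sigma$. For large $k$ we have $d_k=s_k-\sigma_*$, and \eqref{eq:step} gives $t_{k+1}\ge q^{-\sigma_*/A}\,t_k^{1+1/A}$. This is the first part of \eqref{eq:order}, with $\theta:=1/A$.

For the second part, let $\ell:=\log_q(T/\tau)$. We count the indices $k$ with $t_k<T$. They satisfy $d_k\le s_k-s_0\le\ell$. Assign each of them to a point of $\Sigma$ nearest to $s_k$, and consider those assigned to one point. By \eqref{eq:step}, at most two have $d_k<1$. For an integer $i\ge0$, those with $2^i\le d_k<2^{i+1}$ have their $s_k$ in an interval of length $2^{i+2}$ and at least $2^i/A$ apart, so there are at most $4A+1$ of them. Thus the number of iterations needed to reach $T$ is at most
$$
\big((n+1)^2D^2+1\big)\Big(2+(4A+1)\big(1+\log_2(1+\ell)\big)\Big).
$$
Since $\ell\le33\sqrt\nu\ln(T/\tau)$ and $a_k\le k+1$, Corollary~\ref{co:poly} gives the bound on $\mathcal C(T)$. The constants $\theta$ and $\kappa$ depend only on $n$, $\nu$ and $D$.
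\end{proof}

\begin{corollary}\label{co:iter}
Let $\{x(t):t\ge\tau\}$ be bounded. Under {\bf h1}, $\{x_k\}$ converges to a solution $x_*$ of \eqref{eq:ge}. Under {\bf h2}, $\|x_k-x_*\|=O(t_k^{-\alpha})$ for some $\alpha>0$.
\end{corollary}
\begin{proof}
The path is bounded and definable, so it has a limit $x_*\in C$. Let $z\in C$, $v\in F(z)$ and $u\in N_C(z)$. By monotonicity and Proposition~\ref{pr:sc},
$$
\ip{v+u}{z-x(t)}\ge\ip{v}{z-x(t)}\ge-\frac1t\ip{f(x(t))}{z-x(t)}\ge-\frac\nu t .
$$
Hence $\ip{v+u}{z-x_*}\ge0$. The domain of $F$ meets the interior of $C$, so $F+N_C$ is maximal monotone by Rockafellar's sum theorem \cite{Rock}. Therefore $x_*$ solves \eqref{eq:ge}.

The set $C$ contains no line. Indeed, if it contained a line with direction $h\ne0$, then $x+\R h\subset C$ for all $x\in\Omega$. Proposition~\ref{pr:sc} would give $\ip{f(x)}{h}\equiv0$, and so $f'(x)h=0$. It follows that the unit Dikin ellipsoids at the points $x(t)$ are uniformly bounded. Otherwise $C$ would contain arbitrarily long segments with bounded midpoints, and hence a line. By Propositions~\ref{pr:inv} and \ref{pr:kant}(a),
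$$
\|x_k-x(t_k)\|=O(\delta_{j_k})=O(256^{-j_k}).
$$
Since $j_k\to\infty$, we get $x_k\to x_*$.

Assume {\bf h2}. For large $k$ we have $s_k=s_{k-1}+j_k$, so \eqref{eq:jd} gives $(A+1)j_k\ge s_k-\sigma_*$. Thus $\|x_k-x(t_k)\|$ is bounded by a multiple of a negative power of $t_k$. The same is true of $\|x(t_k)-x_*\|$, by Proposition~\ref{pr:deg} and Lemma~\ref{le:osc}, applied on half-lines to suitably scaled coordinates of $x(\cdot)$.
\end{proof}

\section{Special cases}\label{sec:special}
We now apply Theorem~\ref{th:main} to semidefinite programming and to other conic problems. In all of them a Newton step is the solution of one linear system. Afterwards we show that some assumption like {\bf h1} is necessary.

\subsection{Semidefinite programming without strict complementarity}
Let $A_0,\dots,A_n$ be symmetric matrices of order $m$, with $A_1,\dots,A_n$ linearly independent. Let $c\in\R^n$ and $S(x):=A_0+\sum_ix_iA_i$. Consider the dual pair
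\begin{equation}\label{eq:sdp}
\min\big\{\ip cx~:~S(x)\succeq0\big\},\qquad\quad\max\big\{-\tr(A_0Z)~:~\tr(A_iZ)=c_i,\ i=1,\dots,n,\quad Z\succeq0\big\}.
\end{equation}
The duality gap of a feasible pair is $\tr(S(x)Z)$. An optimal pair is strictly complementary if $S(x)+Z\succ0$; we do not assume that one exists. Take $\Omega:=\{x:S(x)\succ0\}$, $F\equiv\{c\}$ and $\varphi:=-\ln\det S$, which is an $m$-self-concordant barrier \cite{NN}. When both problems are strictly feasible, the central path exists for all $t>0$. As usual for path-following methods, we start near it.

\begin{theorem}\label{th:sdp}
For all $m$ and $n$ there are $\theta>0$ and $\kappa>0$ with the following property. Suppose that both problems in \eqref{eq:sdp} are strictly feasible and that $b_\tau(w)\le1/8$. Then the algorithm produces strictly feasible pairs $(x_k,Z_k)$ whose duality gaps $g_k$ tend to zero with $Q$-order at least $1+\theta$, that is,
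$$
g_{k+1}=O\big(g_k^{1+\theta}\big).
$$
For every $\varepsilon\in(0,1)$, it reaches $g_k\le\varepsilon m/\tau$ after at most
$$
\min\Big\{330\sqrt m\,\ln(1/\varepsilon)+4p,\quad\kappa\ln\big(2+\ln(1/\varepsilon)\big)\Big\}
$$
Newton steps. Moreover, $\{x_k\}$ converges to an optimal solution with $R$-order greater than one.
\end{theorem}
\begin{proof}
We have $f_i=-\tr(S^{-1}A_i)$ and $f'_{il}=\tr(S^{-1}A_iS^{-1}A_l)$. So the graphs of $f$ and $F$ form semialgebraic families, with parameters $A_0,\dots,A_n$ and $c$, and Theorem~\ref{th:main} applies.

Let $\hat x_k$ be as in Proposition~\ref{pr:inv}. Put $\hat S:=S(\hat x_k)$ and
$$
V:=\hat S^{-1/2}\big(S(x_k)-\hat S\big)\hat S^{-1/2},\qquad\qquad Z_k:=t_k^{-1}\hat S^{-1/2}(I-V)\hat S^{-1/2}.
$$
Then $\|V\|_F=b_{t_k}(\hat x_k)\le1/8$, so $Z_k\succ0$. The Newton equation $f(\hat x_k)+f'(\hat x_k)(x_k-\hat x_k)+t_kc=0$ says exactly that $\tr(A_iZ_k)=c_i$ for all $i$. Furthermore,
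$$
t_kg_k=\tr\big((I+V)(I-V)\big)=m-\|V\|_F^2\in[m-1/64,\ m].
$$
The claims about $g_k$ now follow from \eqref{eq:poly} and \eqref{eq:order} with $T=\tau/\varepsilon$. By Proposition~\ref{pr:sc}, $\ip{c}{x(t)}$ exceeds the optimal value by at most $m/t$. So for $t\ge\tau$ the path lies in a level set of the first problem, which is bounded because the second is strictly feasible. The last claim follows from Corollary~\ref{co:iter} and \eqref{eq:order}.
\end{proof}

\begin{remark}\label{re:chain}
Consider the minimization of $x_n$ subject to $x_1\ge0$ and $x_{i+1}\ge x_i^2$, where subscripts now denote coordinates. This is a semidefinite program with blocks of order at most two. The matrix $\Lambda_\sigma:=\operatorname{diag}(\sigma^{-2^{i-n}})_{i=1}^n$ changes the barrier by a constant and divides the objective by $\sigma$. Hence $x(\sigma t)=\Lambda_\sigma x(t)$, and the exponents $1,1/2,\dots,2^{1-n}$ all occur. Already for $n=2$, where $x(t)=((2t)^{-1/2},3/(2t))$, no feasible point on the tangent at $x(t)$ has objective value below $x_2(t)/12$. On the other hand, $R(\Lambda_qx)=R(x)\Lambda_q^{-1}$. So the map \eqref{eq:pred} built from $x(t)$ and $x(qt)$ is $\Lambda_q$, and it predicts the path exactly.
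\end{remark}

\subsection{Conic optimization and complementarity problems}
Let $\mathcal V\subset\R^n$ be an affine subspace, $c\in\R^n$, and $H$ a matrix with $\ip{Hh}{h}\ge0$ for all $h$. The mapping
\begin{equation}\label{eq:affine}
F(x):=Hx+c+N_{\mathcal V}(x)
\end{equation}
is maximal monotone and semialgebraic. If $H$ is symmetric, \eqref{eq:ge} is the minimization of $\frac12\ip{Hx}{x}+\ip cx$ over $C\cap\mathcal V$, and \eqref{eq:gap} bounds the error in the objective by $2\nu/t_k$. If $\mathcal V=\R^n$ and $C$ is a cone, \eqref{eq:gap} says that $Hx_k+c$ lies in the dual cone and that $\ip{Hx_k+c}{x_k}\le2\nu/t_k$.

We recall two families of self-concordant barriers. The pointed hyperbolicity cone of a hyperbolic polynomial $P$ has the barrier $-\ln P$; see \cite{Guler}. This covers orthants, second-order cones and semidefinite cones. The quantum relative entropy cone has the barrier
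$$
-\ln\big(z-\tr(X\ln X-X\ln Y)\big)-\ln\det X-\ln\det Y;
$$
see \cite{FawziS}. For matrices of order one this is, up to a linear change of variables, the exponential cone.

\begin{theorem}\label{th:conic}
Let $C$ be a finite product of pointed hyperbolicity cones, exponential cones and quantum relative entropy cones, with the sum of the above barriers. Let $F$ be given by \eqref{eq:affine} and suppose that $b_\tau(w)\le1/8$. Then \eqref{eq:gap}, \eqref{eq:poly} and \eqref{eq:super} hold, and the first $k$ iterations use at most $6k+O(1)$ Newton steps. If all the factors are hyperbolicity cones, then \eqref{eq:order} holds as well.
\end{theorem}
\begin{proof}
By the spectral theorem, the logarithm of a positive definite matrix is definable in $\R_{\exp}$. Hence so are the barriers and their gradients, and {\bf h1} holds. A hyperbolicity cone is semialgebraic and the gradient of $-\ln P$ is rational, which gives {\bf h2} in the last case. Apply Theorem~\ref{th:main}.
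\end{proof}

\subsection{Arbitrary self-concordant barriers}
Without {\bf h1}, no method based on values of $f$ and $f'$ is superlinear for all barriers, even for the minimization of $x$ over a half-line $[a,\infty)$. Consider a deterministic method that chooses points $z_1,z_2,\ldots$, each depending on the previous answers. The answer at $z$ is either ``$z\notin\Omega$'' or the pair $(f(z),f'(z))$. We count the iterates of the method among these points. The proof below is a resisting oracle argument in the manner of \cite{NY}.

\begin{theorem}\label{th:lower}
For every such method there are $a<0$ and a $4$-self-concordant barrier for $\Omega=(a,\infty)$ such that $z_k-a\ge8^{-k}$ whenever $z_k\in\Omega$. The restriction of $f$ to $[0,\infty)$ does not depend on the method, so the point $0$ of the central path and its parameter may be given in advance.
\end{theorem}
\begin{proof}
Let $\rho:(a,\infty)\to(0,\infty)$ be $C^1$, with $1/2\le\rho'\le1$ and $\rho(a+)=0$. Put $f(x):=-\int_x^\infty\rho^{-2}$. Then $f'=\rho^{-2}\ge(x-a)^{-2}$, $|f''|\le2(f')^{3/2}$ and $|f(x)|\le2\int_x^\infty\rho'\rho^{-2}=2f'(x)^{1/2}$. So a primitive of $f$ is a $4$-self-concordant barrier. The values $f(z)$ and $f'(z)$ depend only on the restriction of $\rho$ to $[z,\infty)$.

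We construct $\rho$ from right to left. Let $u_0:=0$ and $\rho(x):=1+3x/4$ for $x\ge0$. Suppose that $k$ points have been answered and that $\rho$ is defined on $[u_k,\infty)$, with $\rho(u_k)=8^{-k}$ and $\rho'(u_k)=3/4$. If $z_{k+1}\ge u_k-\frac32\,8^{-k}$, put $u_{k+1}:=u_k-\frac32\,8^{-k}$. Otherwise put $u_{k+1}:=u_k-8^{-k}$. Extend $\rho$ to $[u_{k+1},\infty)$ as a $C^1$ function with $1/2\le\rho'\le1$, $\rho(u_{k+1})=8^{-k-1}$ and $\rho'(u_{k+1})=3/4$. This is possible because the required mean slope, $7/12$ or $7/8$, lies in $(1/2,1)$. In the first case answer with $f(z_{k+1})$ and $f'(z_{k+1})$, which are now determined. In the second case answer ``$z_{k+1}\notin\Omega$''.

Let $a:=\lim u_k$. The bounds on $\rho'$ give $8^{-k}\le u_k-a\le2\cdot8^{-k}$. In the first case $z_{k+1}\ge u_{k+1}\ge a+8^{-k-1}$. In the second case $z_{k+1}<u_{k+1}-4\cdot8^{-k-1}<a$. So all the answers were correct, and the theorem follows.
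\end{proof}

\section{Final remarks}\label{sec:final}
We have shown that one path-following Newton's method keeps the classical complexity bound and converges superlinearly on all monotone generalized equations with definable data and a central path. This includes all semidefinite programs that are strictly primal and dual feasible.

The results assume exact arithmetic, and they say nothing new about the classical primal-dual algorithms. The constants $1/\theta$ and $\kappa$ given by the proof grow with the algebraic degree $D$, for which general elimination theory gives only bounds exponential in the dimensions. Thus the doubly logarithmic estimate is not a polynomial bound in $m$ and $n$. It would be interesting to know whether a $Q$-order bounded away from one, independently of the dimensions, can be attained by a method of this kind. Another natural task is to extend the analysis to inexact Newton steps and infeasible starting points.

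\begin{thebibliography}{99}\small

\bibitem{AHO} F.~Alizadeh, J.-P.~A.~Haeberly and M.~L.~Overton. Primal-dual interior-point methods for semidefinite programming: convergence rates, stability and numerical results. {\em SIAM J. Optim.}, 8:746--768, 1998.

\bibitem{ABM} F.~Alvarez, J.~Bolte and J.~Munier. A unifying local convergence result for Newton's method in Riemannian manifolds. {\em Found. Comput. Math.}, 8:197--226, 2008.

\bibitem{BM} S.~Basu and A.~Mohammad-Nezhad. On the complexity of analyticity in semi-definite optimization. {\em Adv. in Appl. Math.}, 156, 2024.

\bibitem{ChanSun} Z.~X.~Chan and D.~Sun. Constraint nondegeneracy, strong regularity, and nonsingularity in semidefinite programming. {\em SIAM J. Optim.}, 19:370--396, 2008.

\bibitem{CFM} J.~X.~da~Cruz~Neto, O.~P.~Ferreira and R.~D.~C.~Monteiro. Asymptotic behavior of the central path for a special class of degenerate SDP problems. {\em Math. Program.}, 103:487--514, 2005.

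\bibitem{vdD} L.~van~den~Dries. {\em Tame Topology and O-minimal Structures}. Cambridge University Press, 1998.

\bibitem{FawziS} H.~Fawzi and J.~Saunderson. Optimal self-concordant barriers for quantum relative entropies. {\em SIAM J. Optim.}, 33:2858--2884, 2023.

\bibitem{FS} O.~P.~Ferreira and G.~N.~Silva. Kantorovich's theorem on Newton's method for solving strongly regular generalized equation. arXiv preprint, April 2016.

\bibitem{GP} L.~M.~Gra\~na~Drummond and Y.~Peterzil. The central path in smooth convex semidefinite programs. {\em Optimization}, 51:207--233, 2002.

\bibitem{Guler} O.~G\"uler. Hyperbolic polynomials and interior point methods for convex programming. {\em Math. Oper. Res.}, 22:350--377, 1997.

\bibitem{Josephy} N.~H.~Josephy. Newton's method for generalized equations. Technical Summary Report 1965, Mathematics Research Center, University of Wisconsin--Madison, 1979.

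\bibitem{KKZ} M.~Karapetyants, V.~Kolmogorov and J.~Zapata. A superlinear arclength endgame for corank-one singular polynomial systems. arXiv:2607.06329, 2026.

\bibitem{KSS} M.~Kojima, M.~Shida and S.~Shindoh. Local convergence of predictor-corrector infeasible-interior-point algorithms for SDPs and SDLCPs. {\em Math. Program.}, 80:129--160, 1998.

\bibitem{LSZ} Z.-Q.~Luo, J.~F.~Sturm and S.~Zhang. Superlinear convergence of a symmetric primal-dual path following algorithm for semidefinite programming. {\em SIAM J. Optim.}, 8:59--81, 1998.

\bibitem{Mizuno} S.~Mizuno. A superlinearly convergent infeasible-interior-point algorithm for geometrical LCPs without a strictly complementary condition. {\em Math. Oper. Res.}, 21:382--400, 1996.

\bibitem{MW} R.~D.~C.~Monteiro and S.~J.~Wright. Local convergence of interior-point algorithms for degenerate monotone LCP. {\em Comput. Optim. Appl.}, 3:131--155, 1994.

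\bibitem{MSW} A.~P.~Morgan, A.~J.~Sommese and C.~W.~Wampler. A power series method for computing singular solutions to nonlinear analytic systems. {\em Numer. Math.}, 63:391--409, 1992.

\bibitem{NY} A.~S.~Nemirovsky and D.~B.~Yudin. {\em Problem Complexity and Method Efficiency in Optimization}. Wiley, 1983.

\bibitem{NN} Yu.~Nesterov and A.~Nemirovskii. {\em Interior-Point Polynomial Algorithms in Convex Programming}. SIAM, 1994.

\bibitem{NT} Yu.~Nesterov and L.~Tun\c{c}el. Local superlinear convergence of polynomial-time interior-point methods for hyperbolicity cone optimization problems. {\em SIAM J. Optim.}, 26:139--170, 2016.

\bibitem{Potra} F.~A.~Potra. The Kantorovich theorem and interior point methods. {\em Math. Program.}, 102:47--70, 2005.

\bibitem{PS} F.~A.~Potra and R.~Sheng. A superlinearly convergent primal-dual infeasible-interior-point algorithm for semidefinite programming. {\em SIAM J. Optim.}, 8:1007--1028, 1998.

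\bibitem{RS} J.~Renegar and M.~Shub. Unified complexity analysis for Newton LP methods. {\em Math. Program.}, 53:1--16, 1992.

\bibitem{Robinson} S.~M.~Robinson. Strongly regular generalized equations. {\em Math. Oper. Res.}, 5:43--62, 1980.

\bibitem{Rock} R.~T.~Rockafellar. On the maximality of sums of nonlinear monotone operators. {\em Trans. Amer. Math. Soc.}, 149:75--88, 1970.

\bibitem{RW} R.~T.~Rockafellar and R.~J-B~Wets. {\em Variational Analysis}. Springer, 1998.

\bibitem{SWM} J.~Stoer, M.~Wechs and S.~Mizuno. High order infeasible-interior-point methods for solving sufficient linear complementarity problems. {\em Math. Oper. Res.}, 23:832--862, 1998.

\bibitem{Sturm} J.~F.~Sturm. Superlinear convergence of an algorithm for monotone linear complementarity problems, when no strictly complementary solution exists. {\em Math. Oper. Res.}, 24:72--94, 1999.

\bibitem{TSL} Q.~Tran-Dinh, T.~Sun and S.~Lu. Self-concordant inclusions: a unified framework for path-following generalized Newton-type algorithms. {\em Math. Program.}, 177:173--223, 2019.

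\bibitem{Wilkie} A.~J.~Wilkie. Model completeness results for expansions of the ordered field of real numbers by restricted Pfaffian functions and the exponential function. {\em J. Amer. Math. Soc.}, 9:1051--1094, 1996.

\bibitem{YGTZ} Y.~Ye, O.~G\"uler, R.~A.~Tapia and Y.~Zhang. A quadratically convergent $O(\sqrt nL)$-iteration algorithm for linear programming. {\em Math. Program.}, 59:151--162, 1993.

\end{thebibliography}
\end{document}
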